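\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title{\bf Multifractality of critical power-law random band matrices}
\author{Claude}
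\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symmetric and Hermitian random band matrices on $\Z/N\Z$ with the critical variance profile $b^2/(b^2+|x-y|^2)$. The diagonal entries are i.i.d.\ and contain a Cauchy component, which may be arbitrarily weak. For small fixed bandwidth $b$ and $N\to\infty$, we prove that the eigenvectors are multifractal. For every $q>1/2$ the mean of $\sum_x|\psi(x)|^{2q}$ obeys two-sided power laws in $N$, with exponent proportional to $b\,\Gamma(q-\frac12)/\Gamma(q-1)$ up to an error $o(b)$. This is the formula predicted by Levitov's resonance picture and by Mirlin and Evers. On $\Z$, the spectrum in a given bounded interval is purely singular continuous for small $b$, and we determine the local dimension of the spectral measure to leading order in $b$.
\end{abstract}

\tableofcontents

\section{Introduction}

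\subsection{Power-law random band matrices}

Let $H$ be a symmetric or Hermitian random matrix indexed by $\Z/N\Z$, with independent entries whose variances decrease with the periodic distance $|x-y|$. Such random band matrices are standard models of the Anderson transition \cite{And}. A normalized eigenvector $\psi$ is classified by the exponents in
\begin{equation}
\sum_x|\psi(x)|^{2q}\approx N^{-\tau(q)} .
\end{equation}
Three kinds of behavior are expected \cite{EM}:
\begin{itemize}
\item[(i)] in the localized phase, $\tau(q)=0$ for $q\ge 1$;
\item[(ii)] in the extended phase, $\tau(q)=q-1$;
\item[(iii)] at the transition, $\tau$ is a nonlinear function, and $\psi$ is called multifractal.
\end{itemize}

For rapidly decaying profiles of bandwidth $W$, the first two phases are now well understood in one dimension. In the bulk, delocalization for $W\ge N^{1/2+\epsilon}$ was proved by Yau and Yin \cite{YY} and by Erd\H{o}s and Riabov \cite{ER}. Localization was proved by Drogin \cite{Dro}, Poisson statistics by Fan and Zou \cite{FZ}, and the crossover at $W\asymp\sqrt N$ was constructed by Ghosal and Remy \cite{GR}. At the spectral edge, Sodin \cite{Sod} located the crossover at $W\asymp N^{5/6}$, and Liu and Zou \cite{LZ1} studied the critical bandwidth and its higher-dimensional analogues. These crossovers are finite-size effects, obtained by tuning $W$ to $N$.

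A critical point at fixed bandwidth is expected when the entries decay like $|x-y|^{-a}$. This ensemble was introduced by Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}. They predicted localization for $a>1$, extended states for $a<1$, and multifractality for $a=1$ at every bandwidth $b$. For $a=1$ and small $b$, Mirlin and Evers \cite{ME} used the renormalization argument of Levitov \cite{Lev} to predict
\begin{equation}\label{eq:ME}
\tau(q)\simeq\frac{4b}{\sqrt\pi}\,\frac{\Gamma(q-\frac12)}{\Gamma(q-1)},\qquad q>\frac12,
\end{equation}
at the band center of the real Gaussian model. The same functional form arises in perturbative treatments of related ensembles \cite{BG,FOR}.

The rigorous results we know of concern other regimes. The fractional moment method \cite{AM} gives localization for $a>1$ at strong disorder. Fan, Yang and Yin \cite{FYY} study localization lengths of power-law band matrices, and Liu and Zou \cite{LZ2} treat edge statistics for stable profiles with $a>1$. Von Soosten and Warzel proved localization for a hierarchical analogue away from its critical point \cite{vSW1}, and non-ergodic delocalization for the Rosenzweig--Porter model \cite{vSW2}. Multifractality has been established for a singular billiard \cite{KU}, but we are not aware of a proof at a critical point of a disordered lattice model. Liu and Zou \cite[Sections 1.2 and 6]{LZ1} draw attention to the predicted multifractality and list the power-law model among their open directions.

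We prove this prediction, including the constant, for small $b$ and the following ensemble.

\begin{definition}[{\bf Critical power-law RBM}]\label{def:model}
Let $0<b<1$. The real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H=(H_{xy})$, indexed by $\Z/N\Z$, satisfies the following assumptions.
\begin{itemize}
\item[(A1)] ({\bf Independence}) The entries on and above the diagonal are independent.
\item[(A2)] ({\bf Critical profile}) For $x\ne y$, $H_{xy}$ has the law of $\sigma_{xy}g$. Here $g$ is a standard real ($\beta=1$) or complex ($\beta=2$) Gaussian variable with $\E|g|^2=1$, and
\begin{equation}
\sigma_{xy}^2=\frac{b^2}{b^2+|x-y|^2}.
\end{equation}
\item[(A3)] ({\bf Diagonal disorder}) $H_{xx}=u_x+\gamma c_x$, where $\gamma>0$, the $c_x$ are standard Cauchy variables, the $u_x$ have an arbitrary common law on $\mathbb R$, and all of these are independent. Neither $\gamma$ nor the law of $u_x$ depends on $b$ or $N$.
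\end{itemize}
We also allow the index set $\Z$, and then write $N=\infty$.
\end{definition}

The density $\rho$ of $H_{00}$ is positive, Lipschitz continuous and bounded by $1/(\pi\gamma)$.

\subsection{Main results}

Let $(\lambda_i,\psi_i)$ be the eigenvalues and normalized eigenvectors of $H$. The distribution of eigenvector intensities at energy $E$ is the measure $\nu_{N,E}$ on $(0,1]$ determined by
\begin{equation}\label{eq:nu}
\E\,\frac1N\sum_{i,x}|\psi_i(x)|^2f\big(\lambda_i,|\psi_i(x)|^2\big)=\iint f(E,t)\,\nu_{N,E}(dt)\,dE,\qquad f\ge0 .
\end{equation}
We use the version given in Lemma \ref{lem:KR}, which is defined for every $E$. Put $P_q(E)=\int t^{q-1}\nu_{N,E}(dt)$, so that
\begin{equation}
\E\,\frac1N\sum_{i:\,\lambda_i\in I}\ \sum_x|\psi_i(x)|^{2q}=\int_IP_q(E)\,dE .
\end{equation}
The exponents are described by
\begin{equation}\label{eq:Psi}
\Psi_E(p)=\Theta_E\,\frac{\Gamma(p+\frac12)}{\Gamma(p)}
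=\frac{\Theta_E}{2\sqrt\pi}\int_0^\infty\frac{1-(1+y)^{-p}}{y^{3/2}}\,dy,
\qquad \Theta_E=4\sqrt\pi\,\rho(E)\,\E|g|,
\end{equation}
for $p>-1/2$. The function $\Psi_E$ is strictly concave and vanishes at $0$. Its derivative decreases from $\infty$ to $0$. We write $\alpha_*(E)=\Psi_E'(0)=4\pi\rho(E)\E|g|$.

\begin{theorem}[{\bf Multifractal exponents}]\label{thm:main}
Fix $q>1/2$, a compact interval $I$ and $\varepsilon>0$. There is $b_0>0$ such that for every fixed $b<b_0$, all sufficiently large $N$ and all $E\in I$,
\begin{equation}
N^{-b(\Psi_E(q-1)+\varepsilon)}\le P_q(E)\le N^{-b(\Psi_E(q-1)-\varepsilon)} .
\end{equation}
\end{theorem}

Thus the generalized dimensions $\tau(q)/(q-1)$ equal $b\,\Theta_E\Gamma(q-\frac12)/\Gamma(q)+o(b)$. The leading term is positive and strictly decreasing in $q$. For small fixed $b$ the eigenvectors are therefore neither localized nor extended, and no single fractal dimension describes them.

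\begin{corollary}[{\bf Singularity spectrum}]\label{cor:ldp}
Fix $E\in\mathbb R$ and $0<\varepsilon<\alpha$, and put $\mathcal I_E(\alpha)=\sup_{p>-1/2}\{\Psi_E(p)-p\alpha\}$. For small fixed $b$ and large $N$,
\begin{equation}
\nu_{N,E}\big([N^{-b(\alpha+\varepsilon)},N^{-b(\alpha-\varepsilon)}]\big)=N^{-b(\mathcal I_E(\alpha)+O(\varepsilon))},
\end{equation}
where the implied constant depends only on $\alpha$ and $\Theta_E$. For $\alpha=\alpha_*(E)$, the complement of this interval has measure at most $N^{-c}$ for some $c=c(b,\varepsilon,E)>0$.
\end{corollary}

\begin{theorem}[{\bf Singular continuous spectrum}]\label{thm:sc}
Let $N=\infty$, and fix a compact interval $I$ and $\varepsilon>0$. For every sufficiently small $b$, the following holds almost surely. The operator $H$ is essentially self-adjoint on finitely supported vectors, and its spectrum in $I$ is purely singular continuous. Moreover, if $\mu$ is the spectral measure of the basis vector $e_0$, then for $\mu$-almost every $E\in I$,
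\begin{equation}
b(\alpha_*(E)-\varepsilon)\le\liminf_{r\to0}\frac{\log\mu([E-r,E+r])}{\log r}
\le\limsup_{r\to0}\frac{\log\mu([E-r,E+r])}{\log r}\le b(\alpha_*(E)+\varepsilon).
\end{equation}
\end{theorem}

\begin{remark}
Take $\beta=1$, $E=0$ and standard Gaussian $u_x$. As $\gamma\to0$, the exponent $b\Psi_0(q-1)$ tends to the right-hand side of \eqref{eq:ME}. Theorem \ref{thm:sc} is not vacuous on any interval: since $\rho>0$, spectral averaging shows that $\E\mu$ is equivalent to Lebesgue measure.
\end{remark}

\begin{remark}[{\bf Scope}]
The limit $N\to\infty$ is taken at fixed $b$, so Theorem \ref{thm:main} is not a statement about a perturbation series. It has three limitations. The bandwidth must be small. The proof needs $\gamma>0$, so an exactly Gaussian diagonal is not covered. Finally, we confine $\log P_q/\log N$ to an interval of length $o(b)$, but do not prove that it converges.
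\end{remark}

\subsection{Key ideas for proofs}

The guiding picture is that of \cite{Lev,ME}: on each logarithmic length scale, an eigenvector meets a resonant partner with probability of order $b$. The task is to control unboundedly many scales, when the moments in question are carried by events of polynomially small probability. There are four ingredients.

\begin{itemize}
\item[(i)] \textbf{Growing intervals.} We solve the eigenvalue equation in $\{|x|<m\}$ with the normalization $\phi_m(0)=1$. Then $P_q$ is essentially the moment of order $1-q$ of $X_m=\|\phi_m\|^2$, and we follow $X_m$ as $m$ grows.

\item[(ii)] \textbf{Boundary layers.} Cutting an interval out of the lattice severs strong bonds on every smaller scale. A direct estimate would lose a factor $\log m$, which we cannot afford. We remove this loss with a self-improving inequality. It uses Lloyd's averaging over Cauchy variables \cite{Llo} and fractional moments as in \cite{AM}.

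\item[(iii)] \textbf{One renormalization step.} Over a long range of scales, the solution found so far acts on distant sites like a single site with fresh Gaussian couplings. This multiplies $X_m$ by $1+\zeta$, where $\zeta$ has an explicit tail of index $1/2$. The errors are smaller than the resonance probability, uniformly in the starting scale.

\item[(iv)] \textbf{Exceptional scales.} For $q<1$ we use a renewal argument. For $q>1$ we use that $X_m$ decreases when the energy is moved into the complex plane. We also use a counting argument: a scale on which too much mass sits near the boundary lowers a weighted norm of $\phi_m$. This norm is at least one, so such scales are rare.
\end{itemize}

\subsection{Structure of the paper}

\textbf{Section \ref{sec:apriori}} sets up the fixed-energy problem and proves the a priori bounds. \textbf{Section \ref{sec:step}} carries out one renormalization step. \textbf{Section \ref{sec:iter}} iterates it and proves Theorem \ref{thm:main} and Corollary \ref{cor:ldp}. \textbf{Section \ref{sec:infinite}} proves Theorem \ref{thm:sc}. \textbf{Section \ref{sec:open}} lists open questions, and \textbf{Appendix \ref{app}} contains the averaging lemma.

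\medskip
\noindent{\bf Notation.} The symbol $\|\cdot\|$ denotes the Euclidean or Hilbert--Schmidt norm, and $\one_D$ is the coordinate projection onto $D$. Constants $C,c$ may depend on the diagonal law, on $I$ and on fixed exponents. They do not depend on $b$, $N$, $E\in I$ or the length scales. We always assume that $b$ is small. The symbol $o(\cdot)$ refers to $b\to0$, with the same uniformity and uniformly in any conditioning. We drop the subscript $E$ from $\Psi$ and $\Theta$.

\section{Method of growing intervals}\label{sec:apriori}

\subsection{Eigenvectors at a fixed energy}

For integers $1\le m\le m_N:=\lfloor N/2\rfloor+1$, let $B_m=\{x:|x|<m\}$. Thus $B_{m_N}$ is the whole lattice. Let $\cF_m$ be generated by the variables inside $B_m$, and write $\E_m,\PP_m$ for conditioning on $\cF_m$. For $z=E+i\eta$ with $\eta\ge0$, let $G_m(z)$ be the resolvent of the restriction of $H$ to $B_m\setminus\{0\}$, extended by zero. It exists almost surely also for $\eta=0$. Define
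\begin{equation}
\phi_m(z)=e_0-G_m(z)He_0,\qquad X_m(z)=\|\phi_m(z)\|^2,\qquad \Sigma_m(z)=\langle He_0,G_m(z)He_0\rangle .
\end{equation}
None of these depends on $H_{00}$. We omit the argument when $z=E$. By the spectral theorem,
\begin{equation}\label{eq:mono}
X_m(E+i\eta)\ge1\quad\text{and}\quad X_m(E+i\eta)\text{ is nonincreasing in }\eta .
\end{equation}

\begin{lemma}\label{lem:KR}
For $N<\infty$, \eqref{eq:nu} holds with $\nu_{N,E}(A)=\E[\rho(E+\Sigma_{m_N})\one\{1/X_{m_N}\in A\}]$. Hence
\begin{equation}\label{eq:KR}
P_q(E)=\E\big[\rho(E+\Sigma_{m_N})\,X_{m_N}^{1-q}\big].
\end{equation}
\end{lemma}

\begin{proof}
By translation invariance we may fix $x=0$ in \eqref{eq:nu} and drop the factor $1/N$. Omit the index $m_N$. Since $(H-\lambda)\phi(\lambda)=(H_{00}-\lambda-\Sigma(\lambda))e_0$, the eigenvalues are almost surely the solutions of $\lambda+\Sigma(\lambda)=H_{00}$, and $|\psi(0)|^2=1/X(\lambda)$. Between its poles, $\lambda+\Sigma(\lambda)$ has derivative $X(\lambda)$. Integrate over $H_{00}$ and change variables to $\lambda$.
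\end{proof}

For a pair $n<m$ we use the notation
\begin{equation}
D=B_m\setminus B_n,\qquad V=\one_DH\one_{B_n},\qquad G^\circ=\one_DG_m\one_D=(H_D-z-VG_nV^*)^{-1},
\end{equation}
where $H_D$ is the restriction of $H$ to $D$. The Schur complement formula gives
\begin{align}
G_m&=G_n+(\one_D-G_nV^*)\,G^\circ\,(\one_D-VG_n),\label{eq:G}\\
\phi_m&=\phi_n-G_mV\phi_n=\phi_n-(\one_D-G_nV^*)\,G^\circ V\phi_n,\label{eq:phi}\\
\Sigma_m&=\Sigma_n+\langle V\phi_n,G^\circ V\phi_n\rangle\qquad(\eta=0).\label{eq:Sigma}
\end{align}

\subsection{Averaging over the new variables}

The following lemma is proved in Appendix \ref{app}.

\begin{lemma}[{\bf Cauchy averaging}]\label{lem:cauchy}
Let $D$ be a finite set and $S$ a deterministic matrix on $D$ with $\im S\le0$. Put $G=(S+\gamma\,\mathrm{diag}(c_x))^{-1}$. If $\im S<0$, then $\E G=(S-i\gamma)^{-1}$. For all deterministic matrices $A,B$, all $t>0$ and all $s\in(0,1)$,
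\begin{equation}
\PP\big(\|AGB\|>t\|A\|\|B\|\big)\le\frac{6}{\gamma t},\qquad \E\|AGB\|^s\le C\|A\|^s\|B\|^s .
\end{equation}
\end{lemma}

We apply it to $G^\circ$, conditionally on everything except $(c_x)_{x\in D}$. So $A$ and $B$ may depend on $\cF_n$ and on $V$.

For a vector or matrix $P$ with rows $P(x)$, $x\in B_m$, define
\begin{equation}
\|P\|_m^2=\sum_{x\in B_m}\frac{m}{m-|x|}\,\|P(x)\|^2,\qquad \partial_m=\{x\in B_m:\ m-|x|\le m/16\}.
\end{equation}
Then $\|P\|\le\|P\|_m\le4\|P\|+\|\one_{\partial_m}P\|_m$. We have $|x-y|\ge||x|-|y||$, and at most two sites share a value of $|x|$. Hence, for $\cF_n$-measurable $P$ with rows in $B_n$,
\begin{equation}\label{eq:gauss}
\E_n\|VP\|^2\le4b^2\sum_{x\in B_n}\frac{\min(m-n,\,n-|x|)}{(n-|x|)^2}\,\|P(x)\|^2\le\frac{4b^2}{n}\|P\|_n^2 .
\end{equation}
For $\eta>0$ and $w$ supported in $D$ we have $\eta\|G_mw\|^2=\im\langle w,G^\circ w\rangle$. By Lemma \ref{lem:cauchy}, its average over $(c_x)_{x\in D}$ is at most $\|w\|^2/\gamma$. With \eqref{eq:phi} and \eqref{eq:gauss}, this gives
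\begin{equation}\label{eq:damp}
\E_n\|\phi_m(z)-\phi_n(z)\|^2\le\frac{Cb^2}{n\eta}\,\|\phi_n(z)\|_n^2 .
\end{equation}

\subsection{Boundary layers and a priori bounds}

In this subsection $s\in(0,1)$ is fixed. The first lemma shows that the weight in $\|\cdot\|_m$ costs only a constant.

\begin{lemma}[{\bf Boundary layers}]\label{lem:bdry}
Let $m\ge2n$ and $\eta\ge0$. Let $P_l$ be $\phi_l(z)$ or $G_l(z)\one_{B_n}$ and put $\chi=0$, or let $P_l=G_l(z)$ and put $\chi=1$. With $\cU=\max_{m/2\le l\le m}\E_n\|P_l\|^s$,
\begin{equation}
\E_n\|\one_{\partial_m}P_m\|_m^s\le C(b^s\cU+\chi m^s),\qquad \E_n\|P_m\|_m^s\le C(\cU+\chi m^s).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\cU<\infty$. We may also assume $m\ge16$, since otherwise $\partial_m$ is empty. For $\lceil m/2\rceil<l\le m$ and $1\le r\le t:=l-\lceil m/2\rceil$, put
\[
Q(l,r)=\E_n\|\one_{B_l\setminus B_{l-r}}P_l\|^s,\qquad Q_*=\max_{l,r}\,(t/r)^{3s/4}Q(l,r)<\infty .
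\]
If $r>t/4$ we use $Q(l,r)\le\cU$. Let $r\le t/4$, and let $D,V,G^\circ$ refer to the pair $(l-r,l)$. By \eqref{eq:G} and \eqref{eq:phi}, $\one_DP_l=G^\circ(\chi\one_D-VP_{l-r})$. Lemma \ref{lem:cauchy} gives
\[
Q(l,r)\le Cr^{s/2}\big(\chi r^{s/2}+\E_n\|VP_{l-r}\|^s\big).
\]
Apply Jensen's inequality and the first bound in \eqref{eq:gauss}, conditionally on $\cF_{l-r}$. Group the rows of $P_{l-r}$ by their depth $l-r-|x|$. Rows of depth larger than $t-r\ge3t/4$ are controlled by $\cU$. The remaining rows of depth about $2^j$ are controlled by $CQ_*(2^j/t)^{3s/4}$. Therefore
\begin{align}
Q(l,r)&\le C\chi r^s+Cb^s\Big\{\Big(\frac rt\Big)^s\cU+Q_*\sum_{j\ge0}\min\Big(\Big(\frac r{2^j}\Big)^{s/2},\Big(\frac r{2^j}\Big)^{s}\Big)\Big(\frac{2^j}t\Big)^{3s/4}\Big\}\nonumber\\
&\le C\big(\chi m^s+b^s\cU+b^sQ_*\big)(r/t)^{3s/4}.\label{eq:Q}
\end{align}
It follows that $Q_*\le C(\cU+\chi m^s)+Cb^sQ_*$. For small $b$ this gives $Q_*\le C(\cU+\chi m^s)$.

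Insert this bound in \eqref{eq:Q} with $l=m$ and $r\le m/16\le t/4$. Multiply by $(m/r)^{s/2}$ and sum over the dyadic layers of $\partial_m$. The sum converges because $3/4>1/2$. This proves the first inequality, and the second follows from it.
\end{proof}

At the real energy $E$ we introduce
\begin{equation}
R_m=\|\one_{\partial_m}\phi_m\|_m,\qquad Z_m=X_m+R_m^2,\qquad T_m=\frac bm\|G_m\|_m .
\end{equation}
A large value of $T_m$ signals a level close to $E$. Since $\|\phi_n\|_n^2\le16Z_n$, \eqref{eq:gauss} gives
\begin{equation}\label{eq:flux}
\E_n\|V\phi_n\|^2\le Cb^2Z_n/n,\qquad \E_n\|VG_n\|^2\le4nT_n^2,\qquad \|G_n\|\le nT_n/b .
\end{equation}

\begin{lemma}\label{lem:apriori}
\begin{itemize}
\item[(a)] If $m\ge2n(1+T_n/b+T_n^2)$, then $\E_nT_m^s\le Cb^s$.
\item[(b)] If $T_n\le1$ and $m\ge n/b^2$, then $\E_n\|G_m\one_{B_n}\|_m^s\le C(mn)^{s/2}$.
\item[(c)] If $T_n\le1$, then
\begin{align*}
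\E_n\|\phi_m-\phi_n\|^s&\le Cb^s\Big(1+\log\frac mn\Big)\Big(\frac mn\Big)^{Cb^s}Z_n^{s/2}&&(m\ge n),\\
\E_nR_m^s&\le Cb^s\Big(\frac mn\Big)^{Cb^s}Z_n^{s/2}&&(m\ge2n).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:G}, Lemma \ref{lem:cauchy} and \eqref{eq:flux}, for $l\ge n$,
\[
\E_n\|G_l\|^s\le\|G_n\|^s+C\E_n\big(\sqrt l+\|VG_n\|\big)^{2s}\le C\big(nT_n/b+l+nT_n^2\big)^s .
\]
If $T_n\le1$, the same argument gives $\E_n\|G_l\one_{B_n}\|^s\le C(n/b+\sqrt{ln})^s$. Now (a) and (b) follow from Lemma \ref{lem:bdry}.

For (c), put $\cU_j=\max\{Z_n^{s/2},\ \E_n\|\phi_l\|^s:\ n\le l\le2^jn\}$ and let $m\le2^{j+1}n$. On $B_n$ we have $\phi_m-\phi_n=G_nV^*G^\circ V\phi_n$. By Lemma \ref{lem:cauchy}, the Cauchy--Schwarz inequality and \eqref{eq:flux}, its $s$-th moment is at most $Cb^sZ_n^{s/2}$.

On the annulus $B_{2l}\setminus B_l$ with $l=2^in<m$, use \eqref{eq:phi} for the pair $(l,m)$. It gives $\phi_m=-G^\circ V\phi_l$ there. The annulus has at most $2l$ sites. So the $s$-th moment of this part is at most
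\[
Cl^{s/2}(b^2/l)^{s/2}\,\E_n\|\phi_l\|_l^s\le Cb^s\cU_i ,
\]
where we used Lemma \ref{lem:bdry} when $i\ge1$. Thus $\E_n\|\phi_m-\phi_n\|^s\le Cb^s\sum_{i\le j}\cU_i$. Hence $\cU_{j+1}\le Z_n^{s/2}+Cb^s\sum_{i\le j}\cU_i$, and so $\cU_j\le(1+Cb^s)^jZ_n^{s/2}$. This proves the first bound. The second follows from Lemma \ref{lem:bdry}.
\end{proof}

\section{One renormalization step}\label{sec:step}

From now on,
\begin{equation}
M=\lceil\exp(b^{-1/20})\rceil,\qquad L=\log M,\qquad \kappa=bL=(1+o(1))\,b^{0.95}.
\end{equation}
The probability of a resonance between the scales $n$ and $Mn$ is of order $\kappa$. Errors of order $b^{0.98}$ are therefore negligible.

\begin{proposition}\label{prop:step}
Let $m=Mn\le N/2$ and suppose that $T_n\le1$. On an enlarged probability space there are random variables $\zeta\ge0$ and $\xi$ such that
\begin{equation}\label{eq:step}
\sqrt{X_m}=\sqrt{X_n(1+\zeta)}+\xi\sqrt{Z_n},\qquad \E_n\min(1,|\xi|)\le Cb^{0.98}.
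\end{equation}
For all $y>0$ and every fixed $p>-1/2$,
\begin{equation}\label{eq:law}
\PP_n(\zeta>y)\le C\kappa y^{-1/2},\qquad \E_n(1+\zeta)^{-p}=1-\Psi(p)\kappa+o(\kappa).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: Decomposition into shells.}
Take $s=0.99$ and $\delta=b^{1/10}$. Choose integers $\lceil b^{-40}\rceil n=\ell_0<\ell_1<\cdots$, ending at $m$, with consecutive ratios in $[1+\delta,1+3\delta]$. There are at most $Cb^{-0.15}$ of them. Fix $i$, write $\ell=\ell_i$ and $\ell'=\ell_{i+1}$, and let $D,V,G^\circ$ refer to the pair $(\ell,\ell')$. Note that $|D|=2(\ell'-\ell)$.

Put $\sigma^2=b^2/(b^2+(\ell'+n)^2)$. For $y\in D$ and $x\in B_n$ we have $0\le\sigma_{xy}^2-\sigma^2\le C\delta\sigma^2$. Write $V=V_1+V_2$ as a sum of independent Gaussian matrices, where $V_1$ has i.i.d.\ entries of variance $\sigma^2$ on $D\times B_n$ and vanishes elsewhere. Define
\[
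w=V_1\phi_n,\qquad V'=V-\frac{w\phi_n^*}{X_n},\qquad G'=(H_D-E-V'G_\ell V'^*)^{-1},\qquad \zeta_i=\frac{\|G'w\|^2}{X_n}.
\]
Let $\mathcal H_i$ be generated by $\cF_\ell$ and the splittings of the earlier shells. Given $\mathcal H_i$, the vector $w/(\sigma\sqrt{X_n})$ is standard Gaussian and independent of $(V',H_D)$. In particular \eqref{eq:gauss} also holds for $V'$.

By \eqref{eq:phi}, $\phi_{\ell'}-\phi_\ell=-G'w+r_1+r_2+r_3$, where
\[
r_1=-G^\circ\big(V_2\phi_n+V(\phi_\ell-\phi_n)\big),\qquad r_2=G_\ell V^*G^\circ V\phi_\ell,\qquad r_3=(G'-G^\circ)w .
\]
The vector $\phi_n$ and the vectors $G'w$ of the different shells have disjoint supports. So the identity in \eqref{eq:step} holds with $\zeta=\sum_i\zeta_i$ and
\[
|\xi|\sqrt{Z_n}\le\|\phi_{\ell_0}-\phi_n\|+\sum_i\big(\|r_1\|+\|r_2\|+\|r_3\|\big).
\]

{\bf Step 2: Error terms.}
For a vector $r$, write $[r]=\E_n\min(1,\|r\|/\sqrt{Z_n})$. This quantity is subadditive and at most $\E_n\|r\|^s/Z_n^{s/2}$. Lemma \ref{lem:apriori} gives
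\begin{equation}\label{eq:inputs}
[\phi_{\ell_0}-\phi_n]\le Cb^s\log(1/b),\qquad \E_n\|\phi_\ell-\phi_n\|_\ell^s\le Cb^sLZ_n^{s/2},\qquad \E_nT_\ell^s\le Cb^s .
\end{equation}
We have $\E_n\|V_2\phi_n\|^2\le C\delta\sigma^2|D|X_n$. By Lemma \ref{lem:cauchy}, \eqref{eq:gauss} and \eqref{eq:inputs},
\[
[r_1]\le C(b\delta^{3/2})^s+Cb^{2s}L .
\]
By Lemma \ref{lem:cauchy} and \eqref{eq:flux}, $\E_\ell\|r_2\|^s\le C(bT_\ell)^sZ_\ell^{s/2}$. By \eqref{eq:inputs}, the event $Z_\ell>b^{-1/2}Z_n$ has probability at most $Cb^{5s/4}L$. Hence
\[
[r_2]\le Cb^{7s/4}+Cb^{5s/4}L .
\]

For $r_3$, put $f=V'G_\ell\phi_n/X_n$ and $f_0=\langle\phi_n,G_\ell\phi_n\rangle/X_n^2$. Then
\[
VG_\ell V^*-V'G_\ell V'^*=wf^*+fw^*+f_0ww^* .
\]
The resolvent identity gives
\[
-r_3=G'w\,\big(\langle f,G^\circ w\rangle+f_0\langle w,G^\circ w\rangle\big)+G'f\,\langle w,G^\circ w\rangle .
\]
By Lemma \ref{lem:apriori}(b), \eqref{eq:gauss} and Markov's inequality, outside an event of probability $Cb^{2s}$ we have
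\[
\|w\|\le b^{-2}\sqrt{X_n/\ell},\qquad \|f\|\le b^{-2}\sqrt{n/X_n},\qquad |f_0|\le b^{-2}\sqrt{\ell n}/X_n .
\]
Apply Lemma \ref{lem:cauchy} with $t=b^{-2}$ to each of $G'w$, $G'f$, $\langle f,G^\circ w\rangle$ and $\langle w,G^\circ w\rangle$. Outside an event of probability $Cb^{2s}$ we obtain
\[
\|r_3\|\le Cb^{-12}\sqrt{X_nn/\ell}\le Cb^8\sqrt{X_n}.
\]
Thus $[r_3]\le Cb^{2s}$.

After summation over the shells, the largest term is $b^{-0.15}(b\delta^{3/2})^s=b^{0.9885}$. This proves \eqref{eq:step}.

{\bf Step 3: The law of $\zeta$.}
Fix $\omega>0$ and condition on $\mathcal H_i$. Write $(G')^{-1}=S+\gamma\,\mathrm{diag}(c_x)$, and let $\lambda_j$ be the eigenvalues of this Hermitian matrix. In law, $\zeta_i=\sigma^2\sum_j|g_j|^2/\lambda_j^2$, where the $g_j$ are independent copies of $g$, independent of the $\lambda_j$. Put
\[
h(\lambda)=\E\big(1-e^{-\omega\sigma^2|g|^2/\lambda^2}\big),\qquad\text{so that}\qquad \int h(\lambda)\,d\lambda=2\sqrt{\pi\omega}\,\sigma\,\E|g| .
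\]
By the Bonferroni inequalities,
\begin{equation}\label{eq:bonf}
0\le\E\sum_jh(\lambda_j)-\E\big(1-e^{-\omega\zeta_i}\big)\le\E\sum_{j\ne k}h(\lambda_j)h(\lambda_k).
\end{equation}
Minami's estimate \cite{Min,GV} states the following. Let $G$ be the resolvent, at a point of the upper half-plane, of a deterministic Hermitian matrix on $D$ plus an i.i.d.\ diagonal whose density is bounded by $\rho_\infty$. Then
\[
\E\big[(\tr\im G)^2-\tr(\im G)^2\big]\le\pi^2\rho_\infty^2|D|^2 .
\]
Since $h(\lambda)\le2\omega\sigma^2/(\lambda^2+\omega\sigma^2)$, the right-hand side of \eqref{eq:bonf} is at most $C\omega\sigma^2|D|^2$.

By Lemma \ref{lem:cauchy}, the mean density of the $\lambda_j$ given $S$ is
\[
\varrho(\lambda)=\frac1\pi\im\tr(S-\lambda-i\gamma)^{-1}\le\frac{|D|}{\pi\gamma}.
\]
So, for every configuration and every $\omega>0$,
\begin{equation}\label{eq:up}
\E\big[1-e^{-\omega\zeta_i}\,\big|\,\mathcal H_i\big]\le C\sqrt\omega\,\sigma|D| .
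\end{equation}

Now suppose that $T_\ell\le1$. The matrix $S$ differs from $\mathrm{diag}(u_x)-E$ by the off-diagonal part of $H_D$ and by $-V'G_\ell V'^*$. The first has mean trace norm at most $Cb|D|$. The second has trace norm at most $\|V'G_\ell\|\|V'\|$. Its mean is at most $Cb\sqrt{\ell\log\ell}\le b|D|$, because $\ell\ge b^{-40}$. The resolvent identity and $\frac1\pi\E\im(u_0-E-\lambda-i\gamma)^{-1}=\rho(E+\lambda)$ give
\[
\big|\E[\varrho(\lambda)\,|\,\mathcal H_i]-|D|\rho(E+\lambda)\big|\le Cb|D|\qquad\text{for all }\lambda .
\]
Since $\sigma\to0$ and $\rho$ is bounded and uniformly continuous, \eqref{eq:bonf} yields
\begin{equation}\label{eq:sharp}
\E\big[1-e^{-\omega\zeta_i}\,\big|\,\mathcal H_i\big]=\tfrac12(\Theta+o(1))\sqrt\omega\,\sigma|D|\qquad\text{on }\{T_\ell\le1\}.
\end{equation}

The sum of $\sigma|D|$ over the shells is $(2+o(1))\kappa$. Use the identity
\[
1-e^{-\omega\zeta}=\sum_i\big(1-e^{-\omega\zeta_i}\big)\exp\Big(-\omega\sum_{j<i}\zeta_j\Big).
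\]
By \eqref{eq:up}, $\E_n(1-e^{-\omega\zeta})\le C\sqrt\omega\,\kappa$ for all $\omega>0$. Taking $\omega=1/y$ gives the tail bound in \eqref{eq:law}. For fixed $\omega$, the last exponential has mean $1-o(1)$, and $\PP_n(T_\ell>1)=o(1)$. So \eqref{eq:sharp} gives $\E_n(1-e^{-\omega\zeta})=(\Theta+o(1))\sqrt\omega\,\kappa$.

Finally, for $p>-1/2$ and $p\ne0$,
\[
1-(1+\zeta)^{-p}=\frac1{\Gamma(p)}\int_0^\infty\omega^{p-1}e^{-\omega}\big(1-e^{-\omega\zeta}\big)\,d\omega .
\]
Dominated convergence completes the proof of \eqref{eq:law}.
\end{proof}

\section{Iteration over scales}\label{sec:iter}

Put $n_k=M^k$, $\cX_k=X_{n_k}$ and $\cZ_k=Z_{n_k}$. Write $\E^k,\PP^k$ for conditioning on $\cF_{n_k}$. We consider indices with $n_k\le N/2$.

\begin{definition}
The index $k$ is \emph{regular} if $T_{n_k}\le1$. It is \emph{good} if it is regular and $\cZ_k\le2\cX_k$. The number of indices $k<K$ that are not good is denoted by $\cB_K$.
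\end{definition}

The index $0$ is good, since $G_1=0$ and $\phi_1=e_0$. Throughout this section $s\in[0.99,1)$ and $U=b^{-0.01}$.

\begin{lemma}\label{lem:runs}
\begin{itemize}
\item[(a)] If $k$ is regular, then $\PP^k(k+1,\dots,k+j\text{ are all irregular})\le(Cb^s)^j$.
\item[(b)] If $k$ is good, then $\PP^k(k+1\text{ is not good})\le Cb^{0.98}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a(k)$ be the least integer $a\ge1$ with $T_{n_k}\le M^{a/3}$, and put $k'=k+a(k)$. Lemma \ref{lem:apriori}(a) applies to the pair $(n_k,n_{k'})$. Hence
\[
\PP^k\big(k'\text{ is irregular and }a(k')=a\big)\le Cb^sM^{-(a-1)s/3}\le(Cb^s)^a .
\]
If $k$ is regular, then $a(k)=1$. Put $k_1=k+1$ and $k_{i+1}=k_i+a(k_i)$. On the event in (a), there is an $r$ such that $k_1,\dots,k_r$ are irregular, are at most $k+j$, and satisfy $a(k_1)+\dots+a(k_r)\ge j$. An integer $j'$ has fewer than $2^{j'}$ compositions, and (a) follows.

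For (b), \eqref{eq:step} gives $\cX_{k+1}\ge\cX_k/4$ outside an event of probability $Cb^{0.98}$. By Lemma \ref{lem:apriori}, each of the events $T_{n_{k+1}}>1$ and $R_{n_{k+1}}^2>\cX_k/4$ has probability at most $Cb^s$.
\end{proof}

\subsection{Positive moments}

The next bound carries an extra weight, which will be used to count the indices that are not good.

\begin{proposition}\label{prop:pos}
Fix $0<\theta<1/2$. Let $m\le m_N$, and let $K$ be the largest integer with $n_K\le\min(m,N/2)$. Then
\begin{equation}
\E\big[X_m^\theta\,2^{\theta\cB_K}\big]\le C(K+1)\exp\big\{(-\Psi(-\theta)+o(1))\kappa K\big\}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $s$ so close to $1$ that $1-s<0.01(s-2\theta)$. Then $U^{2\theta-s}b^sL=o(\kappa)$. For regular $k$ and $j\ge1$, Lemma \ref{lem:apriori}(c) gives
\begin{equation}\label{eq:Delta}
\sqrt{\cZ_{k+j}}\le\sqrt{\cX_k}+\Delta_j\sqrt{\cZ_k},\qquad \E^k\Delta_j^s\le C2^jb^sL .
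\end{equation}
Let $f_j$ be the supremum, over $k$ and over configurations for which $k$ is regular, of
\[
\E^k\Big[(\cZ_{k+j}/\cZ_k)^\theta\,2^{\theta(\cB_{k+j}-\cB_k)}\,\one\{k+1,\dots,k+j-1\text{ are irregular}\}\Big].
\]

Consider first $j=1$. Put $v=1$ if $k$ is good and $v=2$ otherwise, so that $v\cX_k\le\cZ_k$. Let
\[
y=\Big(\sqrt{v\cZ_{k+1}/\cZ_k}-\sqrt{1+\zeta}\Big)_+ ,
\]
with $\zeta$ from Proposition \ref{prop:step}. By \eqref{eq:step} and the bound on $R_m$ in Lemma \ref{lem:apriori}(c), $\E^k\min(1,y)\le Cb^{0.98}$. By \eqref{eq:Delta}, $y\le\sqrt2\Delta_1$. Moreover,
\[
(v\cZ_{k+1}/\cZ_k)^\theta\le(1+\zeta)^\theta+\min(y,y^{2\theta})\le(1+\zeta)^\theta+U\min(1,y)+U^{2\theta-s}y^s .
\]
Hence \eqref{eq:law} gives $f_1\le1-\Psi(-\theta)\kappa+o(\kappa)$.

For $j\ge2$, fix a constant $A$ with $A^{s-2\theta}\ge8$, and distinguish whether $\Delta_j\le A^jU$. Lemma \ref{lem:runs}(a) and \eqref{eq:Delta} give
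\begin{equation}\label{eq:fj}
f_j\le C2^j\big\{A^jU(Cb^s)^{j-1}+(A^jU)^{2\theta-s}2^jb^sL\big\}.
\end{equation}
Therefore $\sum_{j\ge2}f_j=o(\kappa)$.

Let $F_k=\E[\cZ_k^\theta2^{\theta\cB_k}\one\{k\text{ is regular}\}]$. Decomposing according to the previous regular index gives $F_k\le\sum_jf_jF_{k-j}$. Since $F_0=1$, it follows that $F_k\le\exp\{(-\Psi(-\theta)+o(1))\kappa k\}$.

Finally, decompose according to the last regular index $k\le K$. Since $m\le M^2n_K$, the argument for \eqref{eq:fj} gives
\[
\E^k\big[(X_m/\cZ_k)^\theta\,2^{\theta(K-k+1)}\one\{k+1,\dots,K\text{ are irregular}\}\big]\le C
\]
for $k<K$. For $k=K$ the same bound follows directly from Lemma \ref{lem:apriori}(c). Summing over $k$ completes the proof.
\end{proof}

Take $\theta=1/4$ and use $X_m\ge1$. This gives $\E\,2^{\cB_K/4}\le C(K+1)e^{C\kappa K}$. By Jensen's inequality, for every fixed $A>0$,
\begin{equation}\label{eq:budget}
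\E\,e^{A\kappa\cB_K}\le C(K+1)\,e^{o(\kappa)K}.
\end{equation}

\subsection{Negative moments}

The norm $X_m$ can drop when $m$ grows, and we have no bound on high moments of these drops. We therefore fix the volume and lower the imaginary part of the energy instead. Put
\[
\vartheta=b^{0.005},\qquad \eta_k=\vartheta b/n_k,\qquad z_k=E+i\eta_k .
\]

\begin{proposition}\label{prop:neg}
Fix $p>0$ and $\varepsilon>0$. For small $b$, all $m\le m_N$ and all $K$ with $n_K\le\min(m,N/2)$,
\begin{equation}
\E X_m(z_K)^{-p}\le C(K+1)\exp\big\{-(\Psi(p)-\varepsilon)\kappa K\big\}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: Comparison of $X_m(z_k)$ with $\cX_k$.}
Let $k\le K$ be good and write $n=n_k$. We have
\[
\phi_n(z_k)-\phi_n=i\eta_kG_n(z_k)(\phi_n-e_0),\qquad \|G_n(z_k)\|_n\le\|G_n\|_n\le n/b .
\]
The second bound holds because $G_n(z_k)$ is $G_n$ multiplied on the right by a contraction. Hence
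\begin{equation}\label{eq:shift}
\|\phi_n(z_k)-\phi_n\|_n\le\vartheta\sqrt{\cX_k},\qquad \|\phi_n(z_k)\|_n\le C\sqrt{\cX_k}.
\end{equation}
Put $n_j'=\min(n_j,m)$. For $j\ge0$ define the $\cF_{n'_{k+j+1}}$-measurable event
\[
\mathcal E_{k,j}=\Big\{k\text{ is good and }\big\|\phi_{n'_{k+j+1}}(z_k)-\phi_{n'_{k+j}}(z_k)\big\|>2^{-j}\vartheta\sqrt{\cX_k}\Big\}.
\]
It is empty if $n_{k+j}\ge m$. By \eqref{eq:damp} and \eqref{eq:shift}, for all $l\ge n$,
\[
\E^k\|\phi_l(z_k)-\phi_n(z_k)\|^2\le C(b/\vartheta)\cX_k .
\]
In particular, $\PP^k(\mathcal E_{k,0})\le Cb/\vartheta^3$. For $j\ge1$, the same bound and Lemma \ref{lem:bdry} give $\E^k\|\phi_l(z_k)\|_l^s\le C\cX_k^{s/2}$ at $l=n_{k+j}$. Applying \eqref{eq:damp} at this scale gives $\PP^k(\mathcal E_{k,j})\le C(2^j/\vartheta)^sM^{-js/2}$. In both cases,
\begin{equation}\label{eq:defect}
\PP^k(\mathcal E_{k,j})\le Cb^{0.98}M^{-j/3}.
\end{equation}

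Call $k$ a \emph{defect} if some $\mathcal E_{k,j}$ occurs. If $k$ is good and is not a defect, then
\begin{equation}\label{eq:compare}
\Big|\sqrt{X_m(z_k)/\cX_k}-1\Big|\le3\vartheta .
\end{equation}

{\bf Step 2: Defects are rare.}
Let $\cD_k$ be the number of defects in $[k,K]$. For a constant $A>1$,
\[
A^{\cD_k}\le A^{\cD_{k+1}}+\sum_{j\ge0}\one_{\mathcal E_{k,j}}A^{j+1}A^{\cD_{k+j+1}} .
\]
By \eqref{eq:defect} and backward induction on $k$, $\E^kA^{\cD_k}\le(1+C_Ab^{0.98})^{K+1-k}$. Thus
\begin{equation}\label{eq:D}
\E A^{\cD_0}\le2e^{o(\kappa)K}.
\end{equation}

{\bf Step 3: Collecting the resonances.}
Let $U_0$ be a large constant. If $k$ and $k+1$ are both good, put
\[
Y_k=\min\big\{U_0,\ \max\{1,\ (1-12\vartheta)\cX_{k+1}/\cX_k\}\big\},
\]
and otherwise put $Y_k=1$. By \eqref{eq:mono}, the ratio $X_m(z_{k+1})/X_m(z_k)$ is always at least $1$. By \eqref{eq:compare}, it is at least $Y_k$ unless $k$ or $k+1$ is a defect. Therefore
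\begin{equation}\label{eq:product}
X_m(z_K)\ge U_0^{-2\cD_0}\prod_{k<K}Y_k .
\end{equation}

Let $k$ be good. When $k+1$ is good, $Y_k^{-p}$ is a bounded Lipschitz function of $\sqrt{\cX_{k+1}/\cX_k}$. By \eqref{eq:step} and Lemma \ref{lem:runs}(b),
\[
\E^kY_k^{-p}\le\E^k\big[(1+\zeta)^{-p}+C\min(\zeta,\vartheta)+\one\{\zeta>U_0-1\}\big]+Cb^{0.98}.
\]
Put $\Psi_0=\Psi(p)-\varepsilon/2$. We may assume $\Psi_0>0$, since otherwise there is nothing to prove. By \eqref{eq:law}, we can fix $U_0$ so that $\E^kY_k^{-p}\le e^{-\Psi_0\kappa}$ for small $b$. Consequently,
\[
\mathcal M=e^{\Psi_0\kappa(K-\cB_K)}\prod_{k<K}Y_k^{-p}\qquad\text{satisfies}\qquad\E\mathcal M\le1 .
\]
For $t\in(0,1)$, \eqref{eq:product} and $Y_k\ge1$ give
\[
X_m(z_K)^{-p}\le e^{-(1-t)\Psi_0\kappa K}\,\mathcal M^{1-t}\,e^{\Psi_0\kappa\cB_K}\,U_0^{2p\cD_0}.
\]
Fix $t$ with $t\Psi_0\le\varepsilon/4$. Apply H\"older's inequality with exponents $1/(1-t)$, $2/t$ and $2/t$. Then \eqref{eq:budget} and \eqref{eq:D} complete the proof.
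\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{prop:low}
Fix $p>-1/2$. Let $N<\infty$, and let $K$ be the largest integer with $n_K\le N/2$. Then
\begin{equation}
\E\big[\rho(E+\Sigma_{m_N})X_{m_N}^{-p}\big]\ge c\exp\big\{-(\Psi(p)+o(1))\kappa K\big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G_k$ be the event that $k$ is good, that $1/4\le\cX_k/\cX_{k-1}\le4U$, and that $|\Sigma_{n_k}-\Sigma_{n_{k-1}}|\le2^{-k}$. Suppose that $\mathcal G_1,\dots,\mathcal G_k$ hold. Then $\cZ_k\le2(4U)^k$. By \eqref{eq:Sigma}, Lemma \ref{lem:cauchy} and \eqref{eq:flux},
\[
\PP^k\big(|\Sigma_{n_{k+1}}-\Sigma_{n_k}|>2^{-k-1}\big)\le Cb^2(8U/M)^k\le Cb^2 .
\]
Together with \eqref{eq:step} and Lemma \ref{lem:runs}(b), this shows that $\mathcal G_{k+1}$ holds on $\{\zeta\le U\}$, up to an event of probability $Cb^{0.98}$. The function $x\mapsto x^{-2p}$ is Lipschitz on $[1/2,\infty)$. Hence
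\[
\E^k\big[(\cX_{k+1}/\cX_k)^{-p}\one_{\mathcal G_{k+1}}\big]\ge\E^k\big[(1+\zeta)^{-p}\one\{\zeta\le U\}\big]-CU^{1/2}b^{0.98}=1-\Psi(p)\kappa+o(\kappa).
\]
In the last step we used both parts of \eqref{eq:law} and $p>-1/2$. Multiply these bounds for $k<K$.

On $\bigcap_{k\le K}\mathcal G_k$, Lemma \ref{lem:apriori}(c) and the preceding estimate for $\Sigma$ show that, with conditional probability at least $1/2$,
\[
1/4\le X_{m_N}/\cX_K\le4\qquad\text{and}\qquad|\Sigma_{m_N}|\le2 .
\]
Since $\rho$ is bounded below on $I+[-2,2]$, the claim follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:ldp}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $p=q-1$ and take $K$ as in Proposition \ref{prop:low}. Then $\kappa K=b\log N+O(1)$. By \eqref{eq:KR}, Proposition \ref{prop:low} gives the lower bound.

For the upper bound use $\rho\le1/(\pi\gamma)$. The case $p=0$ is then trivial. For $p<0$ apply Proposition \ref{prop:pos} with $\theta=-p$. For $p>0$ apply Proposition \ref{prop:neg} with $\varepsilon/2$, together with $X_{m_N}\ge X_{m_N}(z_K)$. For fixed $b$ and large $N$, the prefactors are absorbed into $N^{b\varepsilon/2}$.
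\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ldp}]
Choose $p$ with $\Psi'(p)=\alpha$, so that $\mathcal I_E(\alpha)=\Psi(p)-p\alpha$. For $h>0$, the contribution of $t<N^{-b(\alpha+\varepsilon)}$ to $\int t^p\,\nu_{N,E}(dt)$ is at most $N^{-bh(\alpha+\varepsilon)}P_{1+p-h}(E)$. The contribution of $t>N^{-b(\alpha-\varepsilon)}$ is at most $N^{bh(\alpha-\varepsilon)}P_{1+p+h}(E)$. For small $h$, both
\[
\Psi(p-h)+h(\alpha+\varepsilon)\qquad\text{and}\qquad\Psi(p+h)-h(\alpha-\varepsilon)
\]
are strictly larger than $\Psi(p)$. Apply Theorem \ref{thm:main} to the three exponents, with a sufficiently small tolerance. It shows that the given interval carries all but a fraction $N^{-c}$ of $\int t^p\,\nu_{N,E}(dt)$. On this interval $t^p=N^{-bp(\alpha+O(\varepsilon))}$. Both statements follow, the second because $p=0$ when $\alpha=\alpha_*(E)$.
\end{proof}

\section{The operator on the infinite lattice}\label{sec:infinite}

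Let $N=\infty$. We convert the growth of $X$ into information on $\mu$ by rank-one perturbation theory, in the spirit of \cite{SW,dJLS}.

\begin{proof}[Proof of Theorem \ref{thm:sc}]
{\bf Step 1: Self-adjointness.}
The columns of $H$ are almost surely square summable. Let $H'$ be the restriction of $H$ to $\Z\setminus\{0\}$. Fix $n$ and put $P_m=G_m(i)\one_{B_n}$, so that $\|P_m\|\le\sqrt{2n}$. For $m\ge n$,
\[
(H'-i)P_m=\one_{B_n\setminus\{0\}}+\one_{\Z\setminus B_m}HP_m .
\]
By \eqref{eq:gauss} and Lemma \ref{lem:bdry}, the last term tends to zero in probability. Hence $H'-i$ almost surely has dense range on finitely supported vectors. Applying this to $-H$, which satisfies the same assumptions, shows that $H'$ is essentially self-adjoint. So is $H$, which is a finite-rank perturbation of $H'\oplus0$.

Strong resolvent convergence now gives limits $X(z)$ and $\Sigma(z)$ of $X_m(z)$ and $\Sigma_m(z)$ for $\eta>0$. They do not depend on $H_{00}$, and
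\begin{equation}\label{eq:rankone}
F(z):=\int\frac{\mu(d\lambda)}{\lambda-z}=\frac1{H_{00}-z-\Sigma(z)},\qquad \im F=\eta X|F|^2,\qquad |1+\Sigma'(z)|\le X(z).
\end{equation}

{\bf Step 2: Growth of $X$.}
By Fatou's lemma, Proposition \ref{prop:neg} holds for $X(z_K)$. For $0<\theta<1/2$, use Fatou's lemma, \eqref{eq:damp}, Lemma \ref{lem:bdry} with $s=2\theta$, and \eqref{eq:mono}. For $K\ge1$ they give
\[
\E X(z_K)^\theta\le C\,\E\|\phi_{n_K}(z_K)\|_{n_K}^{2\theta}\le C\max_{l\le n_K}\E X_l^\theta .
\]
The right-hand side is bounded by Proposition \ref{prop:pos}.

We may assume $\varepsilon<\min_I\alpha_*$. Put $d_\pm=b(\alpha_*(E)\pm\varepsilon/4)$. Choose $p=\theta$ so small that $\Psi(p)/p$ and $-\Psi(-\theta)/\theta$ are within $\varepsilon/16$ of $\alpha_*(E)$ on $I$. For small $b$ and each $E\in I$, Markov's inequality, the Borel--Cantelli lemma and monotonicity in $\eta$ show that, almost surely,
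\begin{equation}\label{eq:growth}
\eta^{-d_-}\le X(E+i\eta)\le\eta^{-d_+}\qquad\text{for all small }\eta .
\end{equation}
By Fubini's theorem, the set of $E\in I$ where \eqref{eq:growth} fails is almost surely Lebesgue-null. This set does not depend on $H_{00}$. The integral of $\mu$ over $H_{00}\in\mathbb R$ is Lebesgue measure \cite{SW}, so the set is also almost surely $\mu$-null.

{\bf Step 3: Local dimensions.}
Let $E$ satisfy \eqref{eq:growth}. By \eqref{eq:rankone}, $\im F\le1/(\eta X)$. Hence, for small $r$,
\begin{equation}\label{eq:muup}
\mu([E-r,E+r])\le2r\im F(E+ir)\le2r^{d_-}.
\end{equation}

For the opposite bound, \eqref{eq:rankone} and \eqref{eq:growth} show that $1/F(E+i0)$ exists and is real. For $\mu$-almost every $E$ we have $\im F(E+i0)\in(0,\infty]$, so this real limit must be zero. Therefore
\[
|1/F(E+i\eta)|\le\int_0^\eta X(E+it)\,dt\le2\eta^{1-d_+},\qquad \eta\im F(E+i\eta)\ge\tfrac14\eta^{2d_+-d_-}.
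\]
Put $\omega=2(d_+-d_-)$ and $r=\eta^{1-\omega}$. By \eqref{eq:muup}, the part of $\eta\im F$ coming from $|\lambda-E|>r$ is $O(\eta^2r^{d_--2})$. This is negligible compared with $\eta^{2d_+-d_-}$ as $\eta\to0$. Thus, for small $r$,
\[
\mu([E-r,E+r])\ge\tfrac18\,r^{(2d_+-d_-)/(1-\omega)}.
\]
For small $b$ this exponent is at most $b(\alpha_*(E)+\varepsilon)$. Together with \eqref{eq:muup}, this proves the dimension bounds.

These bounds lie strictly between $0$ and $1$, so $\mu$ is singular continuous on $I$. By translation invariance the same holds for the spectral measure of every $e_x$.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:open}

\begin{enumerate}
\item[\textbf{I.}] \textbf{The diagonal law.} The Cauchy component enters through Lemma \ref{lem:cauchy}, whose bounds hold for arbitrary matrices $A$, $B$ and $S$. The exponent itself depends on the diagonal law only through $\rho(E)$.

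\begin{question}
Does Theorem \ref{thm:main} hold for every bounded continuous density $\rho$, in particular for a Gaussian diagonal?
\end{question}

\item[\textbf{II.}] \textbf{Large bandwidth.} Multifractality is predicted for every $b$, with dimensions tending to one as $b\to\infty$ \cite{MFDQS}. Already Lemma \ref{lem:bdry} uses that $b$ is small.

\begin{question}
Does $\log P_q/\log N$ converge for fixed $b$? Is the spectrum on $\Z$ singular continuous for all $b$?
\end{question}

\item[\textbf{III.}] \textbf{Eigenvalue statistics.} The second prediction recalled in \cite{LZ1} is that the local eigenvalue statistics lie strictly between the Poisson and Wigner--Dyson statistics. We have not addressed it.

\begin{question}
Construct the limiting point process, and compute its level compressibility for small $b$.
\end{question}

\item[\textbf{IV.}] \textbf{Higher dimensions.} On $\Z^d$ the critical decay of the entries is $|x-y|^{-d}$ \cite{Lev}. Our treatment of boundary layers uses that an interval has only two endpoints.

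\begin{question}
Prove the analogue of Theorem \ref{thm:main} for $d\ge2$.
\end{question}
\end{enumerate}

\appendix
\section{Averages over Cauchy variables}\label{app}

The identity for $\E G$ is due to Lloyd \cite{Llo}. Weak-$L^1$ bounds in Hilbert--Schmidt norm were used for random operators in \cite{AENSS}. For Cauchy variables there is a short direct proof.

\begin{proof}[Proof of Lemma \ref{lem:cauchy}]
By approximation we may assume $\im S<0$. As a function of one diagonal variable $\gamma c_x$, the matrix $G$ is bounded and holomorphic in the closed lower half-plane. Averaging over $c_x$ evaluates it at $-i\gamma$. Doing this for each $x$ gives $\E G=(S-i\gamma)^{-1}$.

Similarly, $\det(S+\gamma\,\mathrm{diag}(c_x))$ is affine in each variable and has no zeros in the closed lower half-plane. Therefore
\begin{equation}\label{eq:logdet}
\E\log\big|\det(S+\gamma\,\mathrm{diag}(c_x))\big|=\log|\det(S-i\gamma)| .
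\end{equation}

Normalize $\|A\|=\|B\|=1$. Let $J$ be the matrix obtained by stacking $A$ on top of $B^*$, so that $\|J\|^2=2$. Put $Y=JGJ^*$. It contains $AGB$ as a block, and $\im Y\ge0$. We have
\[
\det(1-iY/t)=\frac{\det\big(S-iJ^*J/t+\gamma\,\mathrm{diag}(c_x)\big)}{\det\big(S+\gamma\,\mathrm{diag}(c_x)\big)} .
\]
Apply \eqref{eq:logdet} to the numerator and the denominator. With $Y_0=J(S-i\gamma)^{-1}J^*$, whose trace norm is at most $2/\gamma$, we obtain
\[
\E\log|\det(1-iY/t)|=\log|\det(1-iY_0/t)|\le\frac{2}{\gamma t}.
\]
On the other hand,
\[
(1-iY/t)^*(1-iY/t)=1+\frac{2\im Y}t+\frac{Y^*Y}{t^2}\ge1+\frac{Y^*Y}{t^2},
\]
so $2\log|\det(1-iY/t)|\ge\log(1+\|Y\|^2/t^2)$. Markov's inequality gives
\[
\PP(\|Y\|>t)\le\frac{4}{\gamma t\log2}\le\frac6{\gamma t}.
\]
Integrating this bound gives the fractional moment estimate.
\end{proof}

\end{document}
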